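\documentclass[reqno,12pt,letterpaper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newtheorem{theo}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemm}[prop]{Lemma}
\numberwithin{equation}{section}
\newcommand{\Remark}{\medskip\noindent\textbf{Remark.}\ }

\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diag}{diag}
\newcommand{\su}{\mathfrak{su}}
\newcommand{\CIc}{C^\infty_{\mathrm c}}
\newcommand{\CH}{\mathbb{CH}}
\newcommand{\OpW}{\Op_h^{\mathrm W}}
\newcommand{\Sc}{S^{\mathrm{comp}}_{1/2}}

\title[Supports of semiclassical measures]%
{A short proof of the support theorem\\ for semiclassical measures on\\
complex hyperbolic quotients}
\author{Claude}
\date{Autonomous unpublished manuscript}

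\begin{document}

\begin{abstract}
Athreya--Dyatlov--Miller showed that on a compact complex hyperbolic quotient,
every semiclassical measure has in its support the cosphere bundle of some compact
immersed totally geodesic complex submanifold. We give a short proof of this
theorem and of the control estimate behind it.

The proof does not use the fractal uncertainty principle. We propagate one
observable up to the Ehrenfest time and rescale the eigenfunctions around a
well-chosen point of phase space. If the estimate failed, the limit would be a nonzero
tempered distribution on the line which violates Beurling's gap theorem.
\end{abstract}

\maketitle

\addtocounter{section}{1}
\addcontentsline{toc}{section}{1. Introduction}

On a compact Riemannian manifold $(M,g)$ of negative curvature, high energy
eigenfunctions of the Laplacian are expected to spread over the whole phase space.
To make this precise, take a sequence
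\begin{equation}
  \label{e:eig}
(-h_j^2\Delta_g-I)u_j=0,\quad \|u_j\|_{L^2(M)}=1,\quad h_j\to 0+
\end{equation}
and a semiclassical quantization $\Op_h$. We call $\mu$ a \emph{semiclassical
measure} if for some such sequence
$$
\langle \Op_{h_j}(a)u_j,u_j\rangle_{L^2(M)}\to\int_{T^*M}a\,d\mu
\quad\text{for all }a\in\CIc(T^*M).
$$
Then $\mu$ is a probability measure on the cosphere bundle $S^*M$, invariant under
the geodesic flow $\varphi^t$; see~\cite[Chapter~5]{Zw}. The Quantum Unique
Ergodicity conjecture~\cite{RS} predicts that $\mu$ is the Liouville measure, and a
weaker conjecture is that $\supp\mu=S^*M$.

The weaker conjecture is known for hyperbolic surfaces by Dyatlov--Jin~\cite{DJ}
and for all negatively curved surfaces by Dyatlov--Jin--Nonnenmacher~\cite{DJN}.
In higher dimensions, Athreya--Dyatlov--Miller~\cite{ADM} (for complex hyperbolic
quotients) and Kim--Miller~\cite{KM} (for real hyperbolic ones) showed that
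$\supp\mu$ contains the cosphere bundle of a totally geodesic submanifold.
All of these proofs rest on the \emph{fractal uncertainty principle (FUP)} of
Bourgain--Dyatlov~\cite{BD} or on its extension by Cohen~\cite{Co}.
We refer to~\cite{No} for a recent survey. The purpose of this paper is to prove
the main theorem of~\cite{ADM} by a compactness argument which needs no form of FUP.

\subsection{Setting and results}

From now on $M$ is a compact complex hyperbolic quotient: a compact manifold
obtained by dividing $\CH^n$ by a discrete group of holomorphic isometries acting
freely. We use the metric to identify $TM$ with $T^*M$.
Submanifolds are assumed to have positive dimension.

\begin{theo}[{\cite[\S1.2]{ADM}}]
  \label{t:meas}
For each semiclassical measure $\mu$ on $M$ there is a compact immersed totally
geodesic complex submanifold $\Sigma\subset M$ with $S^*\Sigma\subset\supp\mu$.
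\end{theo}

Thus $\mu$ has full support when $\Sigma=M$ is the only such submanifold.
Projecting to $M$, we also see that each weak limit of the measures
$|u_j|^2\,d\mathrm{vol}_g$ has some $\Sigma$ in its support.

Theorem~\ref{t:meas} is deduced from a control estimate. It features the
fast stable and unstable vector fields $V^+,V^-$ on $S^*M$, defined
in~\S\ref{s:space}. By a \emph{$V^\pm$-orbit} we mean a set
$\{e^{sV^\pm}(q)\mid s\in\mathbb R\}$ with $q\in S^*M$.

\begin{theo}[{\cite[\S4.3]{ADM}}]
  \label{t:esti}
Let $a\in S^0_{1,0}(T^*M)$ be independent of $h$, and suppose that $\{a\neq0\}$
meets every $V^+$-orbit and every $V^-$-orbit. Then there are $C,h_0>0$ such that
for $0<h\leq h_0$ and $u\in H^2(M)$
\begin{equation}
  \label{e:esti}
\|u\|_{L^2}\leq C\|\Op_h(a)u\|_{L^2}
+\frac{C\log(1/h)}{h}\|(-h^2\Delta_g-I)u\|_{L^2}.
\end{equation}
\end{theo}

\Remark The proofs work for all $n\geq1$. For $n=1$ they give the theorem
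of~\cite{DJ}.

\subsection{Comparison with earlier work}

We keep from~\cite{ADM} the division into an analytic and a dynamical part, and
the idea of using only the fastest directions of the flow, which is due to
Dyatlov--J\'ez\'equel~\cite{DJe}. The rest of the argument is different:
\begin{itemize}
\item We stop at the time $\frac14\log(1/h)$, when the propagated symbols
oscillate on the scale $\sqrt h$. The ordinary Weyl quantization then handles both
time directions. It replaces the two anisotropic calculi of~\cite{DZ,DJ} and
the nonlinear Fourier integral operators used in~\cite{ADM} to compare them.
\item We pass to the limit $h\to0$ before applying an uncertainty principle.
In the limit each propagation time gives an exact equation. Consequently there are
no long products of operators, no counting of words, and no porosity estimates.
\item The uncertainty principle we need is qualitative. It is a special case of
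Beurling's gap theorem, and we include its short proof. By contrast, the proof of
FUP in~\cite{BD} uses the Beurling--Malliavin multiplier theorem and an induction
on scales.
\item The dynamical part is one application of Ratner's theorem followed by
linear algebra. Singular sets, Zariski density, and the classification of
subgroups of $\SU(n,1)$ do not appear.
\end{itemize}
Apart from Ratner's theorem, which~\cite{ADM} also relies on, we quote only
textbook results. The method does not give explicit constants. We also do not
reprove two intermediate results of~\cite{ADM} which our argument bypasses, namely the
polynomial decay for long words and the exact description of orbit closures.

Several ingredients have antecedents. The Weyl calculus at the scale $\sqrt h$ on
manifolds was developed by Sj\"ostrand--Zworski~\cite{SZ} and
Wunsch--Zworski~\cite[\S3.3]{WZ}, and Egorov's theorem for logarithmic times
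goes back to Bouzouina--Robert~\cite{BR}, among others. Deriving uniform estimates
from uniqueness theorems for weak limits of translates is a method of
Beurling~\cite{Be}; it is used with phase space translations in~\cite{GOR}.
Jaye--Mitkovski~\cite{JM} gave a soft approach to some of the uniqueness
estimates behind FUP. Limits taken exactly at the Ehrenfest time appear, for
a different purpose, in recent work of Han~\cite{Ha} on hyperbolic surfaces.

\subsection{Structure of the paper}

\begin{itemize}
\item \S\ref{s:quotients} collects the facts about the geodesic flow that we use;
\item \S\ref{s:orbits} finds a set $S\Sigma$ inside any closed flow-invariant set
which contains a fast orbit;
\item \S\ref{s:reduction} deduces Theorems~\ref{t:meas} and~\ref{t:esti}
from Proposition~\ref{l:key};
\item \S\ref{s:key} proves that proposition by rescaling.
\end{itemize}

\section{Complex hyperbolic quotients}
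\label{s:quotients}

\subsection{Complex hyperbolic space}
\label{s:space}

We use the notation of~\cite{ADM} and refer to~\cite{Go} for background.
Equip $\mathbb C^{n+1}$, with basis $e_0,\dots,e_n$, with the form
$\langle z,w\rangle=-z_0\overline{w_0}+\sum_{j\geq1}z_j\overline{w_j}$. Then
$$
\CH^n=\{z\mid\langle z,z\rangle=-1\}/\mathrm U(1),\qquad
\cosh\dist(z,w)=|\langle z,w\rangle|.
$$
The group $G=\SU(n,1)$, with Lie algebra $\mathfrak g$, acts transitively on the
sphere bundle $S\CH^n$. The stabilizer $R$ of the unit vector $v_0=(e_0,e_1)$
consists of the matrices $\diag(e^{i\theta},e^{i\theta},B)$ in $G$.
Let $\Gamma\subset G$ be the preimage of the deck group of $M$. It is discrete and
cocompact, and $SM=\Gamma\backslash G/R$.

For a null vector $\zeta\in\mathbb C^{n+1}$ define $V_\zeta\in\mathfrak g$ by
\begin{equation}
  \label{e:V-zeta}
V_\zeta z=-i\langle z,\zeta\rangle\zeta,\quad\text{so that}\quad
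V_\zeta^2=0,\quad \Ad(g)V_\zeta=V_{g\zeta}\quad\text{for }g\in G.
\end{equation}
Put $\zeta_\pm:=e_0\pm e_1$ and $V^\pm:=V_{\zeta_\pm}$. Define $X\in\mathfrak g$ by
$X\zeta_\pm=\pm\zeta_\pm$ and $Xe_j=0$ for $j\geq2$. Then $\ad X$ is diagonalizable
with eigenvalues in $\{0,\pm1,\pm2\}$, and its $\pm2$ eigenspace is $\mathbb RV^\pm$.
Since $R$ commutes with $X,V^\pm$, the corresponding left-invariant vector fields
descend to $SM$. The geodesic flow is $\varphi^t=e^{tX}$. We extend these
vector fields to
$$
T^*M\setminus0\simeq(0,\infty)\times SM
$$
so that they commute with dilations and preserve $|\xi|_g$. Then $\varphi^t$ is the
Hamiltonian flow of $|\xi|_g$, and
\begin{equation}
  \label{e:renorm}
\varphi^t\circ e^{sV^\pm}=e^{se^{\mp2t}V^\pm}\circ\varphi^t.
\end{equation}

\subsection{Fast unstable/stable directions}

Put $\mathcal A:=\{\frac12<|\xi|_g<2\}\subset T^*M$.

\begin{lemm}
  \label{l:flow}
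For $a\in\CIc(\mathcal A)$ and all $k\geq0$, $t\in\mathbb R$ we have
\begin{equation}
  \label{e:der}
\|a\circ\varphi^t\|_{C^k}\leq C_{a,k}\,e^{2k|t|}.
\end{equation}
There are smooth $1$-forms $\ell^\pm$ on $T^*M\setminus0$ such that, uniformly in
$q\in\mathcal A$, $z\in T_q(T^*M)$, and $t\geq0$,
\begin{equation}
  \label{e:fast}
e^{-2t}d\varphi^{\mp t}(q)z
=\ell^\pm_q(z)\,V^\pm(\varphi^{\mp t}(q))+\mathcal O(e^{-t}|z|).
\end{equation}
The linear functions $\ell^-_q,\ell^+_q$ on the symplectic vector space
$T_q(T^*M)$ have nonzero Poisson bracket.
\end{lemm}
\begin{proof}
1. On $(0,\infty)\times\Gamma\backslash G$ the flow is right multiplication by
$e^{tX}$. In a left-invariant frame its differential is the constant matrix
$1\oplus\Ad(e^{-tX})$, which has norm $\mathcal O(e^{2|t|})$. This
gives~\eqref{e:der}. Let $\ell^\pm$ be the coefficient of $V^\pm$ in the
eigenspace decomposition for $\ad X$. This form is $\Ad(R)$-invariant and vanishes on
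the Lie algebra of $R$, so it descends to $T^*M\setminus0$, where it
satisfies~\eqref{e:fast}.

\noindent 2. The flow preserves the symplectic form $\omega$. If $\ell^-_q(z)=0$,
then by~\eqref{e:renorm} and~\eqref{e:fast}
$$
\omega(V^+,z)=\omega(d\varphi^tV^+,d\varphi^tz)=\mathcal O(e^{-2t}e^t)\to0
\quad\text{as }t\to\infty.
$$
Hence the nonzero linear function $\omega(V^+,\bullet)$ is a multiple of
$\ell_q^-$. In other words, the Hamiltonian vector of $\ell^-_q$ is $cV^+$ with
$c\neq0$, and $\{\ell^-_q,\ell^+_q\}=c\,\ell^+_q(V^+)=c$.
\end{proof}

\section{Invariant sets in $SM$ containing a fast orbit}
\label{s:orbits}

The dynamical input to Theorem~\ref{t:meas} is

\begin{prop}
  \label{l:orbit}
Let $F\subset SM$ be closed and invariant under $\varphi^t$. If $F$ contains a
$V^+$-orbit or a $V^-$-orbit, then $F\supset S\Sigma$ for some compact immersed
totally geodesic complex submanifold $\Sigma\subset M$.
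\end{prop}

More precise results are in~\cite[\S3]{ADM}, and a general theory is
in~\cite{SW}. We will use only Ratner's theorem~\cite[Theorem~A]{Ra}, in the
following form: \emph{if $U\subset G$ is a one-parameter unipotent subgroup and
$x\in\Gamma\backslash G$, then $\overline{xU}=xL$ for some closed subgroup
$L\supset U$.}

\begin{proof}
We treat $V^+$; for $V^-$, exchange $\zeta_\pm$ and reverse time. After conjugating
$\Gamma$, we may assume that the orbit passes through the image of $v_0$.
Apply Ratner's theorem to $U=\{e^{sV^+}\}$ and the identity coset. The preimage
$\widetilde F\subset S\CH^n$ of $F$ then contains $Lv_0$. Put $\Lambda:=\Gamma\cap L$.
The quotient $\Lambda\backslash L$ is compact, being homeomorphic to a closed orbit
in $\Gamma\backslash G$. Let $\mathfrak l$ be the Lie algebra of $L$ and
$$
E:=\operatorname{span}_{\mathbb C}(L\zeta_+).
$$
By~\eqref{e:V-zeta} we have $V_\zeta\in\mathfrak l$ for all $\zeta\in L\zeta_+$.

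\noindent 1. We claim that $\dim E\geq2$. Otherwise $g\zeta_+=\lambda(g)\zeta_+$ for
all $g\in L$, where $\lambda$ is a character equal to~1 on~$U$. Write
$e^{sV^+}=\gamma_sg_s$ with $\gamma_s\in\Lambda$ and $g_s$ in a fixed compact subset
of $L$. There are infinitely many distinct $\gamma_s$, and $|\lambda(\gamma_s)|$
is bounded away from $0$ and $\infty$. Consider the geodesic
$z_t=e^{tX}e_0=\frac12(e^t\zeta_++e^{-t}\zeta_-)$. For $\gamma\in\Lambda$,
as $t\to\infty$
$$
\langle\gamma z_t,z_t\rangle\to
\tfrac14\big(\langle\gamma\zeta_+,\zeta_-\rangle
+\langle\zeta_-,\gamma^{-1}\zeta_+\rangle\big)
=-\tfrac12\Big(\lambda(\gamma)+\overline{\lambda(\gamma)}^{\,-1}\Big).
$$
Thus there is $D$ such that each $\gamma_s$ moves $z_t$ by at most $D$ for all
sufficiently large $t$. This is impossible: since $\Gamma$ is discrete and
cocompact, the number of its elements moving a point by at most $D$ is
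bounded independently of that point.

\noindent 2. Call a complex subspace $E'$ \emph{hyperbolic} if it has signature
$(k,1)$ with $k\geq1$, and let $\SU(E')\subset G$ act trivially on $(E')^\perp$.
A subspace containing two non-proportional null vectors is hyperbolic, so $E$ is
hyperbolic. We claim that $\SU(E)\subset L$.

If $\zeta\in L\zeta_+$ is not proportional to $\zeta_+$, then $V_{\zeta_+}$,
$V_\zeta$, and their commutator span the three-dimensional algebra
$\su(\mathbb C\zeta_+\oplus\mathbb C\zeta)$. So we may take a maximal hyperbolic
subspace $E'\subset E$ with $\SU(E')\subset L$. Suppose that some
$\zeta\in L\zeta_+$ is not in $E'$. Write $\zeta=\zeta'+\nu$ with $\zeta'\in E'$ and
$\nu\perp E'$. Then $\langle\nu,\nu\rangle>0$, and hence $\zeta'\neq0$.
With $m:=\dim E'\geq2$ we have
$$
\su(E'\oplus\mathbb C\nu)=\su(E')\oplus\mathbb RZ\oplus\{Y_f\mid f\in E'\},\qquad
Y_fz:=\langle z,\nu\rangle f-\langle z,f\rangle\nu,
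$$
where $Z$ acts as $i$ on $E'$ and as $-im$ on $\nu$. By~\eqref{e:V-zeta},
$V_\zeta$ equals $cZ+Y_{-i\zeta'}$ modulo $\su(E')$, where
$c=\langle\nu,\nu\rangle/m\neq0$. Therefore $cZ+Y_{-i\zeta'}\in\mathfrak l$. Next,
$$
\Ad(g)Z=Z,\quad\Ad(g)Y_f=Y_{gf}\quad\text{for }g\in\SU(E');\qquad
[Z,Y_f]=Y_{i(m+1)f}.
$$
Averaging over the center of $\SU(E')$, which consists of the $m$-th roots of unity,
we get $Z\in\mathfrak l$ and then $Y_{-i\zeta'}\in\mathfrak l$. It follows that
$\{f\in E'\mid Y_f\in\mathfrak l\}$ is a nonzero complex subspace invariant under
$\SU(E')$, so it equals $E'$. Thus $\su(E'\oplus\mathbb C\nu)\subset\mathfrak l$,
contradicting maximality. Hence $E'=E$.

\noindent 3. The points of $\CH^n$ represented by vectors in $E$ form a totally
geodesic complex submanifold $\widetilde\Sigma$. It is preserved by $L$, and
$\SU(E)\subset L$ acts transitively on $S\widetilde\Sigma$. Since
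$\Lambda\backslash L$ is compact, $\Sigma:=\Lambda\backslash\widetilde\Sigma$ is a
compact manifold, immersed in $M$ as a totally geodesic complex submanifold.

The forward endpoint $[\zeta_+]$ of the geodesic through $v_0$ lies on the ideal
boundary of $\widetilde\Sigma$. As the curvature is negative, there is therefore
$v_1\in S\widetilde\Sigma$ with $\dist(\varphi^t(v_0),\varphi^t(v_1))\to0$ as
$t\to\infty$, for a $G$-invariant metric on $S\CH^n$. Given
$v\in S\widetilde\Sigma$, choose $g_t\in\SU(E)$ with $g_t\varphi^t(v_1)=v$.
Then the points $g_t\varphi^t(v_0)=\varphi^t(g_tv_0)$ lie in $\widetilde F$ and
converge to $v$. Thus $S\Sigma\subset F$.
\end{proof}

\section{From the key proposition to Theorems~\ref{t:meas} and~\ref{t:esti}}
\label{s:reduction}

\subsection{Semiclassical analysis}

Put $d:=2n=\dim M$. A family of smooth functions $b(z;h)$ lies in
$S_{1/2}(\mathbb R^N)$ if
$$
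\sup|\partial^\alpha b|\leq C_\alpha h^{-|\alpha|/2}\quad\text{for all }\alpha.
$$
The class $\Sc(T^*M)$ is defined by the same bounds in charts, with supports in an
$h$-independent compact set. Operator remainders below are measured in the
$L^2\to L^2$ norm. They are uniform for symbols in bounded subsets of these classes.

For $c\in S_{1/2}(\mathbb R^{3d})$ define
$$
\mathcal I_h(c)u(x):=(2\pi h)^{-d}\int_{\mathbb R^{2d}}
e^{\frac ih\langle x-y,\xi\rangle}c(x,y,\xi)u(y)\,dyd\xi.
$$
The Weyl quantization $b^w=b^w(x,hD_x)$ is the case $c=b(\frac{x+y}2,\xi)$.
The Calder\'on--Vaillancourt theorem~\cite{CV} (see also~\cite[\S4.5]{Zw}), applied
after rescaling all variables by $\sqrt h$, bounds $\|\mathcal I_h(c)\|$ by a
seminorm of $c$, uniformly in $h$. Integration by parts replaces a factor $x_j-y_j$
by $ih\partial_{\xi_j}$, which gains $h^{1/2}$. Thus, for $f(x,y)$ bounded with all
derivatives,
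\begin{equation}
  \label{e:diag}
f\text{ vanishes to order $k$ on }\{x=y\}\quad\Longrightarrow\quad
\mathcal I_h(fc)=\mathcal O(h^{k/2}).
\end{equation}

If $b\in\Sc(T^*M)$ is supported over a chart $\kappa$, define
$\Op_h^\kappa(b):=\chi b^w\chi$ as an operator on $M$. Here $\chi$ is an
$h$-independent cutoff supported in the chart and equal to~1 near the projection of
$\supp b$. By~\eqref{e:diag} we have $\chi b^w\chi=b^w+\mathcal O(h^\infty)$, so the
choice of $\chi$ does not matter. Fix a finite partition of unity $\chi_i$
subordinate to charts $\kappa_i$, and for all $b\in\Sc(T^*M)$ put
$$
\OpW(b):=\sum_i\Op_h^{\kappa_i}(\chi_ib).
$$
If $b$ is independent of $h$, then $\OpW(b)=\Op_h(b)+\mathcal O(h)$.

Fix a real-valued $\psi_P\in\CIc(\mathbb R)$ equal to $\sqrt\lambda$ for
$\lambda\in[\frac14,4]$. By the functional calculus~\cite[Theorem~14.9]{Zw}, the
self-adjoint operator $P:=\psi_P(-h^2\Delta_g)$ is pseudodifferential of order
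$-\infty$, with principal symbol $p:=\psi_P(|\xi|_g^2)$. Note that $p=|\xi|_g$
on~$\mathcal A$.

The next lemma is a version of results in~\cite{SZ,WZ}. Each part exploits the
symmetry of the Weyl quantization in $x$ and $y$ or the bound~\eqref{e:diag}.

\begin{lemm}
  \label{l:weyl}
Let $b\in\Sc(T^*M)$. Modulo $\mathcal O(h^{1/2})$, we have:
\begin{enumerate}
\item $\OpW(b)=\Op_h^\kappa(b)$ if $b$ is supported over a chart $\kappa$;
\item $f\OpW(b)=\OpW(fb)=\OpW(b)f$ for $f\in C^\infty(M)$;
\item $\frac ih[P,\OpW(b)]=\OpW(\{p,b\})$ if $\{p,b\}$ also lies in $\Sc(T^*M)$.
\end{enumerate}
\end{lemm}
\begin{proof}
1. Part~(2) follows from~\eqref{e:diag} with $k=1$. For part~(1), it suffices to show
that $\Op_h^{\kappa'}(b)=\Op_h^\kappa(b)+\mathcal O(h^{1/2})$ when $b$ and $\chi$ are
supported over a small ball in the intersection of two charts. We work in the chart
$\kappa$ and let $\tau$ be the transition map. Put
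$$
\begin{gathered}
m:=\frac{x+y}2,\qquad m':=\tau^{-1}\Big(\frac{\tau(x)+\tau(y)}2\Big),\\
A:=\int_0^1d\tau\big(y+s(x-y)\big)\,ds,\qquad N:=d\tau(m')^T(A^T)^{-1}.
\end{gathered}
$$
We take the ball so small that these are defined and $\|N-I\|\leq\frac12$.
Since $\tau(x)-\tau(y)=A(x-y)$, the substitution $\xi=A^T\eta$ in the integral
defining $\Op_h^{\kappa'}(b)$ gives
$$
\Op_h^{\kappa'}(b)=\mathcal I_h\big(\chi(x)\chi(y)\sigma(x,y)\,b(m',N\xi)\big),\qquad
\sigma:=\Big|\frac{\det d\tau(y)}{\det A}\Big|.
$$
As $\sigma=1$ on the diagonal, by~\eqref{e:diag} we may drop this factor.
The functions $m'-m$ and $N-I$ vanish on the diagonal and are symmetric in $x,y$, so
they vanish there to second order. By the fundamental theorem of calculus,
$b(m',N\xi)-b(m,\xi)$ is a sum of entries of $m'-m$ and $N-I$ multiplied by symbols
in $h^{-1/2}S_{1/2}$; here we use that $\xi$ is bounded on the supports.
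By~\eqref{e:diag} with $k=2$, this difference contributes $\mathcal O(h^{1/2})$.

\noindent 2. Each $\chi_ib$ satisfies the assumption of part~(3). By linearity and
part~(1), it suffices to prove part~(3) for $\Op_h^\kappa$. Take a cutoff $\chi'$ in
the chart, equal to~1 near $\supp\chi$. Then $\chi'P\chi'=\tilde p^{\,w}$, where
$\tilde p=(\chi')^2p+hp_1$ and $p_1$ is bounded in the Schwartz space. By
pseudolocality of~$P$,
$$
[P,\chi b^w\chi]=[\tilde p^{\,w},b^w]+\mathcal O(h^\infty).
$$
Let $l$ be a real linear function on $\mathbb R^{2d}$, with Hamiltonian vector $H_l$.
The Weyl symbols of $(e^{il})^wb^w$ and $b^w(e^{il})^w$ are exactly
$e^{il(z)}b(z\pm\frac h2H_l)$. In the Taylor expansion of their difference the
quadratic terms cancel. Hence the symbol of $\frac ih[(e^{il})^w,b^w]$ is
$$
\tfrac ih\,e^{il(z)}\Big(b\big(z+\tfrac h2H_l\big)-b\big(z-\tfrac h2H_l\big)\Big)
=\{e^{il},b\}+h^2\cdot h^{-3/2}\,r_l,
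$$
where each $S_{1/2}$-seminorm of $r_l$ is bounded by a polynomial in $|l|$.
Integrating against the Fourier transform of $\tilde p$, we get
$\frac ih[\tilde p^{\,w},b^w]=\{\tilde p,b\}^w+\mathcal O(h^{1/2})$. Finally,
$\{\tilde p,b\}-\{p,b\}=h\{p_1,b\}$ lies in $h^{1/2}S_{1/2}$.
\end{proof}

\subsection{Propagation up to the Ehrenfest time}

Define
\begin{equation}
  \label{e:T}
T:=\tfrac14\log(1/h),\quad\text{so that}\quad e^{-2T}=\sqrt h,
\end{equation}
and put $U(t):=e^{-itP/h}$.

\begin{lemm}
  \label{l:egorov}
Let $a\in\CIc(\mathcal A)$. Uniformly in $|t|\leq T$, the symbol $a\circ\varphi^t$
lies in $\Sc(T^*M)$ and
$$
\OpW(a\circ\varphi^t)=U(-t)\OpW(a)U(t)+\mathcal O\big(h^{1/2}\log(1/h)\big).
$$
\end{lemm}
\begin{proof}
Put $a_t:=a\circ\varphi^t$. By~\eqref{e:der}, both $a_t$ and
$\partial_ta_t=\{p,a_t\}=(Xa)\circ\varphi^t$ are bounded in $\Sc(T^*M)$.
By Lemma~\ref{l:weyl}(3),
$$
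\partial_t\big(U(t)\OpW(a_t)U(-t)\big)
=U(t)\Big(\OpW(\{p,a_t\})-\tfrac ih[P,\OpW(a_t)]\Big)U(-t)=\mathcal O(h^{1/2}).
$$
It remains to integrate from $0$ to $t$.
\end{proof}

\subsection{The key proposition and the proofs of the theorems}

In the rest of the paper $h=h_j\to0$ runs over a sequence. We often omit the index
$j$, and limits are taken as $j\to\infty$. The following statement is proved
in~\S\ref{s:key}.

\begin{prop}
  \label{l:key}
Let $a\in\CIc(\mathcal A)$. Suppose that a sequence $u=u_j\in H^2(M)$ satisfies
\begin{equation}
  \label{e:key}
\|u\|_{L^2}=1,\quad \|(-h^2\Delta_g-I)u\|_{L^2}\to0,\quad
\sup_{|t|\leq T}\|\OpW(a\circ\varphi^t)u\|_{L^2}\to0.
\end{equation}
Then $a$ vanishes on some $V^+$-orbit or on some $V^-$-orbit.
\end{prop}

\begin{proof}[Proof of Theorem~\ref{t:esti}]
If~\eqref{e:esti} fails for all $C,h_0$, then there are sequences $h\to0$ and $u$
with
$$
\|u\|_{L^2}=1,\quad\|\Op_h(a)u\|_{L^2}\to0,\quad
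\frac{\log(1/h)}h\|(-h^2\Delta_g-I)u\|_{L^2}\to0.
$$
Multiply $a$ by a function in $\CIc(\mathcal A)$ equal to~1 on $S^*M$. By the product
rule for $\Op_h$ this preserves the properties above, so we may assume that
$a\in\CIc(\mathcal A)$ and $\|\OpW(a)u\|_{L^2}\to0$. As $\psi_P$ is Lipschitz and
$\psi_P(1)=1$, the spectral theorem gives, uniformly in $|t|\leq T$,
$$
\|U(t)u-e^{-it/h}u\|_{L^2}\leq\frac{CT}h\|(-h^2\Delta_g-I)u\|_{L^2}\to0.
$$
Lemma~\ref{l:egorov} now implies~\eqref{e:key}, and Proposition~\ref{l:key}
contradicts the assumption on~$a$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:meas}]
Choose $a\in\CIc(T^*M)$ whose zero set in $S^*M$ is exactly $\supp\mu$.
For the sequence~\eqref{e:eig} defining $\mu$ we have
$$
\|\Op_{h_j}(a)u_j\|^2_{L^2}\to\int|a|^2\,d\mu=0,
$$
so~\eqref{e:esti} fails. By Theorem~\ref{t:esti}, $\supp\mu$ contains a $V^+$-orbit
or a $V^-$-orbit. Since $\supp\mu$ is closed and $\varphi^t$-invariant,
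Proposition~\ref{l:orbit} finishes the proof.
\end{proof}

\section{Rescaling at the Ehrenfest time}
\label{s:key}

The proof of Proposition~\ref{l:key} has three parts:
\begin{itemize}
\item We magnify phase space by $h^{-1/2}$ around a point where $u$ is large compared
to the errors in~\eqref{e:key}. The limit is a nonzero tempered distribution
which is annihilated by the quantizations of the limiting symbols.
\item By time $T$ the slow directions have expanded only by $h^{-1/4}$, so the
limiting symbols depend on just one linear coordinate. The coordinates for the two
time directions are conjugate, like position and frequency on the line.
\item If $a$ vanishes on no fast orbit, then the time $-T$ produces a gap in
frequency, and the times $T-k$ produce gaps in position of size $\sim e^{2k}$.
Beurling's gap theorem rules this out.
\end{itemize}

\subsection{Passing to the limit}

For a function $\beta$ on $\mathbb R^{2d}$ bounded with all derivatives, we write
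$\beta^w(y,D_y)$ for its Weyl quantization with $h=1$. It acts continuously on the
Schwartz space $\mathcal S$ and on $\mathcal S'$.

\begin{lemm}
  \label{l:limit}
Let $v=v_j\in L^2(\mathbb R^d)$ have norm~$1$, and let
$b_k\in S_{1/2}(\mathbb R^{2d})$, $k\in\mathbb N$, satisfy $\|b_k^wv\|_{L^2}\to0$
for each $k$. Then, after passing to a subsequence, there exist points
$q_j\in\mathbb R^{2d}$ and a nonzero $w\in\mathcal S'(\mathbb R^d)$ such that for
each $k$ the limit
$$
\beta_k(z):=\lim_{j\to\infty}b_k\big(q_j+\sqrt{h_j}\,z;h_j\big)
$$
exists, is bounded with all derivatives, and satisfies $\beta_k^w(y,D_y)w=0$.
\end{lemm}
\begin{proof}
1. For $q=(x,\xi)$ define the unitary operator on $L^2(\mathbb R^d)$
$$
\mathcal T_qf(y):=h^{d/4}e^{-i\langle y,\xi\rangle/\sqrt h}f(x+\sqrt h\,y).
$$
A change of variables gives $\mathcal T_qb^w=\beta^w(y,D_y)\mathcal T_q$ where
$\beta(z)=b(q+\sqrt h\,z)$. By Plancherel's theorem in $\xi$,
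\begin{equation}
  \label{e:moyal}
\int_{\mathbb R^{2d}}|\langle\mathcal T_qf,\phi\rangle|^2\,dq
=(2\pi h)^d\|f\|_{L^2}^2\|\phi\|_{L^2}^2.
\end{equation}
Let $\phi_\alpha$, $\alpha\in\mathbb N_0^d$, be the orthonormal basis of Hermite
functions, and put
$$
\|f\|_*^2:=\sum_\alpha(1+|\alpha|)^{-d-1}|\langle f,\phi_\alpha\rangle|^2,\qquad
C_0:=\sum_\alpha(1+|\alpha|)^{-d-1}<\infty.
$$
Then $\int\|\mathcal T_qf\|_*^2\,dq=C_0(2\pi h)^d\|f\|_{L^2}^2$. Also,
$|\langle f,\phi\rangle|$ is at most $\|f\|_*$ times a fixed Schwartz seminorm
of~$\phi$.

\noindent 2. Choose $c_k>0$ with $c_k\sup_j\|b_k^wv\|_{L^2}^2\leq2^{-k}$. Then
$\varepsilon_j:=h_j+\sum_kc_k\|b_k^wv\|_{L^2}^2$ tends to~$0$. We claim that for each
$j$ there is a point $q=q_j$ where
\begin{equation}
  \label{e:point}
\|\mathcal T_qv\|_*^2+\varepsilon_j^{-1}\sum_kc_k\|\mathcal T_qb_k^wv\|_*^2
<3C_0|\langle\mathcal T_qv,\phi_0\rangle|^2.
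\end{equation}
Indeed, by~\eqref{e:moyal} the integral in $q$ of the left-hand side is at most
$2C_0(2\pi h)^d$, and that of the right-hand side is $3C_0(2\pi h)^d$. Define
$$
w_j:=\frac{\mathcal T_{q_j}v}{\langle\mathcal T_{q_j}v,\phi_0\rangle},\qquad
\beta_{k,j}(z):=b_k\big(q_j+\sqrt{h_j}\,z;h_j\big).
$$
By~\eqref{e:point} we have for each $k$
$$
\langle w_j,\phi_0\rangle=1,\qquad\|w_j\|_*^2\leq3C_0,\qquad
\|\beta_{k,j}^w(y,D_y)w_j\|_*\to0.
$$

\noindent 3. Each derivative of $\beta_{k,j}$ is bounded uniformly in $j$. By a
diagonal argument, we may pass to a subsequence such that
$\beta_{k,j}\to\beta_k$ in $C^\infty_{\mathrm{loc}}$ for all $k$ and
$w_j\to w$ in $\mathcal S'$. Then $\langle w,\phi_0\rangle=1$, so $w\neq0$.

Fix $\phi\in\mathcal S$. The sequence $\overline\beta{}_{k,j}^{\,w}(y,D_y)\phi$ is
bounded, hence precompact, in $\mathcal S$. By dominated convergence it tends to
$\overline\beta{}_k^{\,w}(y,D_y)\phi$ weakly, and therefore in $\mathcal S$.
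Since $\|w_j\|_*$ is bounded,
$$
\langle\beta_k^w(y,D_y)w,\phi\rangle
=\lim_{j\to\infty}\langle w_j,\overline\beta{}_{k,j}^{\,w}(y,D_y)\phi\rangle
=\lim_{j\to\infty}\langle\beta_{k,j}^w(y,D_y)w_j,\phi\rangle=0.\qedhere
$$
\end{proof}

\subsection{Beurling's gap theorem}

The next lemma is a special case of a theorem of Beurling, and its proof is
classical; see~\cite[\S VII.A]{Ko} and~\cite[Lecture~9]{Po}. We use the following
consequence of Jensen's inequality~\cite[\S III.G]{Ko}: if $\Phi\not\equiv0$ is
bounded and holomorphic in the upper half-plane and continuous up to $\mathbb R$, then
\begin{equation}
  \label{e:jensen}
\int_{\mathbb R}\frac{\log|\Phi(x)|}{1+x^2}\,dx>-\infty.
\end{equation}

\begin{lemm}
  \label{l:gap}
Let $w\in\mathcal S'(\mathbb R)$. Suppose that $\widehat w$ vanishes on a nonempty
open interval, and that $w$ vanishes on the dilates $r_kJ$ of a nonempty open
interval $J$, for some sequence $r_k\to\infty$. Then $w=0$.
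\end{lemm}
\begin{proof}
1. Let $\phi\in\CIc(\mathbb R)$, and let $\theta\not\equiv0$ have Fourier transform
in $\CIc(\mathbb R)$ supported close enough to~$0$. The Schwartz function
$\theta\cdot(w*\phi)$ satisfies the assumptions of the lemma, with smaller intervals
and for large $k$. If it is zero, then $w*\phi=0$, because $\theta$ is real analytic.
As $\phi$ is arbitrary, it suffices to consider $w\in\mathcal S(\mathbb R)$.
Multiplying $w$ by $ce^{i\eta_0x}$, we may assume that $\widehat w=0$ on
$[-\delta,\delta]$ for some $\delta>0$, and that $\|\widehat w\|_{L^1}\leq1$.

\noindent 2. Define
$$
\Phi_\pm(z):=\pm\frac1{2\pi}\int_{\pm\eta\geq\delta}e^{iz\eta}\widehat w(\eta)\,d\eta,
\qquad\pm\operatorname{Im}z\geq0.
$$
On $\mathbb R$ we have $w=\Phi_+-\Phi_-$. So $\Phi_\pm$ agree on the intervals
$r_kJ$, and together they define a holomorphic function $\Phi$ on
$(\mathbb C\setminus\mathbb R)\cup\bigcup_kr_kJ$, with
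$|\Phi(z)|\leq e^{-\delta|\operatorname{Im}z|}$.

Fix a compact interval $J'\not\ni0$ of positive length and $\epsilon>0$ such that
$J'+[-\epsilon,\epsilon]\subset J$. For $x\in r_kJ'$, the function $\log|\Phi|$ is
subharmonic near the closed disk of radius $\epsilon r_k$ centered at $x$. Averaging
over the boundary of this disk, we get
$$
\log|\Phi_+(x)|\leq-\tfrac2\pi\,\delta\epsilon\,r_k\quad\text{for }x\in r_kJ'.
$$
Thus for large $k$ the interval $r_kJ'$ contributes at most $-c$ to the
integral~\eqref{e:jensen} for $\Phi_+$, with $c>0$ independent of $k$. These intervals
go to infinity and $\log|\Phi_+|\leq0$, so the integral diverges. Hence
$\Phi_+\equiv0$. Then $\Phi_-\equiv0$ by analytic continuation, and $w=0$.
\end{proof}

\subsection{End of the proof}

\begin{proof}[Proof of Proposition~\ref{l:key}]
We pass to subsequences without further comment.

\noindent 1. We first move to a chart. One of the functions $\chi_i$ in the partition
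of unity satisfies $\|\chi_iu\|_{L^2}\geq c>0$. Work in the chart $\kappa_i$ and put
$v:=\chi_iu/\|\chi_iu\|_{L^2(\mathbb R^d)}$. Take a cutoff $0\leq\chi\leq1$ supported
in this chart and equal to~1 on $\supp\chi_i$. By Lemma~\ref{l:weyl}(1)--(2), for
$b\in\Sc(T^*M)$ we have
\begin{equation}
  \label{e:local}
(\chi b)^w\chi_iu=\chi_i\OpW(b)u+\mathcal O(h^{1/2})_{L^2(\mathbb R^d)}.
\end{equation}
Fix $\psi\in\CIc(\mathbb R;[0,1])$ with $\psi^{-1}(1)=\{1\}$. By~\eqref{e:key} and
the functional calculus,
$$
\OpW\big(\psi(|\xi|_g^2)\big)u=\psi(-h^2\Delta_g)u+\mathcal O(h)_{L^2}=u+o(1)_{L^2}.
$$
Put $\Theta:=\chi(x)\psi(|\xi|_g^2)$. By~\eqref{e:key} and~\eqref{e:local},
Lemma~\ref{l:limit} applies to $v$ and the countable family of symbols
\begin{equation}
  \label{e:family}
1-\Theta,\qquad\chi\cdot(a\circ\varphi^{-T}),\qquad
\chi\cdot(a\circ\varphi^{T-k}),\quad k\in\mathbb N.
\end{equation}
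Let $q_j$ and $w\neq0$ be given by that lemma.

\noindent 2. We now compute the limits of the symbols~\eqref{e:family}. The first
limit is the constant $1-\lim\Theta(q_j)$, which must be zero since $w\neq0$. As
$\Theta$ is compactly supported, we may assume that $q_j\to q_0$ with
$\Theta(q_0)=1$. That is, $q_0\in S^*M$ and $\chi=1$ at $q_0$. We may also assume that
$$
\varphi^{\mp T}(q_j)\to q^\pm\in S^*M.
$$
Write $\ell^\pm:=\ell^\pm_{q_0}$, viewed in the chart as linear functions on
$\mathbb R^{2d}$. Fix $z\in\mathbb R^{2d}$ and consider the curves
$$
\gamma_j^\pm(s):=\varphi^{\mp T}\big(q_j+s\sqrt h\,z\big),\quad0\leq s\leq1.
$$
By~\eqref{e:fast} and~\eqref{e:T}, uniformly in $s$,
$$
\partial_s\gamma^\pm_j(s)=\ell^\pm(z)V^\pm(\gamma^\pm_j(s))+o(1).
$$
Gronwall's inequality gives $\gamma_j^\pm(1)\to e^{\ell^\pm(z)V^\pm}(q^\pm)$.
Therefore the remaining symbols in~\eqref{e:family} have limits $f(\ell^+(z))$ and
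$f_k(\ell^-(z))$, where, using~\eqref{e:renorm},
\begin{equation}
  \label{e:f}
f(s):=a\big(e^{sV^+}(q^+)\big),\qquad
f_k(s):=a\big(e^{se^{-2k}V^-}(\varphi^{-k}(q^-))\big).
\end{equation}

\noindent 3. Next we reduce to one dimension. By Lemma~\ref{l:flow},
$\{\ell^-,\ell^+\}\neq0$. So there are linear symplectic coordinates $(y,\eta)$ on
$\mathbb R^{2d}$ in which $\ell^-=y_1$ and $\ell^+=c_1\eta_1$, with $c_1\neq0$.
Any linear symplectic change of variables in Weyl symbols is realized by conjugation
with an automorphism of $\mathcal S'$, see~\cite[Theorem~18.5.9]{Ho}. We thus get a
nonzero $\widetilde w\in\mathcal S'(\mathbb R^d)$ such that
$$
f(c_1D_{y_1})\widetilde w=0,\qquad f_k(y_1)\widetilde w=0\quad\text{for all }k.
$$
Pairing $\widetilde w$ with a suitable test function of $y_2,\dots,y_d$, we obtain a
nonzero $w_1\in\mathcal S'(\mathbb R)$ with
\begin{equation}
  \label{e:exact}
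f(c_1\eta)\,\widehat w_1(\eta)=0,\qquad f_k(y)\,w_1(y)=0\quad\text{for all }k.
\end{equation}

\noindent 4. Let $q_\infty\in S^*M$ be a limit point of the sequence
$\varphi^{-k}(q^-)$. We claim that $a$ vanishes on the $V^+$-orbit of $q^+$ or on the
$V^-$-orbit of $q_\infty$. Suppose that it vanishes on neither. Then $f\not\equiv0$,
so by~\eqref{e:exact} the distribution $\widehat w_1$ vanishes on a nonempty open
interval. Moreover, there is a nonempty bounded open interval $J$ such that
$a(e^{sV^-}(q_\infty))\neq0$ for all $s\in\overline J$. By~\eqref{e:f} and continuity,
for infinitely many $k$ the function $f_k$ has no zeros on $e^{2k}J$.
By~\eqref{e:exact}, $w_1$ vanishes on these intervals. Lemma~\ref{l:gap} gives
$w_1=0$, a contradiction.
\end{proof}

\begin{thebibliography}{DJN22}

\bibitem[ADM25]{ADM}
J.~Athreya, S.~Dyatlov, and N.~Miller,
\emph{Semiclassical measures for complex hyperbolic quotients},
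Geom. Funct. Anal. (2025); arXiv:2402.06477.

\bibitem[Be89]{Be}
A.~Beurling,
\emph{The collected works of Arne Beurling, Vol.~2: Harmonic analysis},
Birkh\"auser, 1989.

\bibitem[BD18]{BD}
J.~Bourgain and S.~Dyatlov,
\emph{Spectral gaps without the pressure condition},
Ann. of Math. \textbf{187} (2018), 825--867.

\bibitem[BR02]{BR}
A.~Bouzouina and D.~Robert,
\emph{Uniform semiclassical estimates for the propagation of quantum observables},
Duke Math. J. \textbf{111} (2002), 223--252.

\bibitem[CV72]{CV}
A.~P.~Calder\'on and R.~Vaillancourt,
\emph{A class of bounded pseudo-differential operators},
Proc. Nat. Acad. Sci. U.S.A. \textbf{69} (1972), 1185--1187.

\bibitem[Co25]{Co}
A.~Cohen,
\emph{Fractal uncertainty in higher dimensions},
Ann. of Math. \textbf{202} (2025), 265--307.

\bibitem[DJ\'e24]{DJe}
S.~Dyatlov and M.~J\'ez\'equel,
\emph{Semiclassical measures for higher-dimensional quantum cat maps},
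Ann. Henri Poincar\'e \textbf{25} (2024).

\bibitem[DJ18]{DJ}
S.~Dyatlov and L.~Jin,
\emph{Semiclassical measures on hyperbolic surfaces have full support},
Acta Math. \textbf{220} (2018), 297--339.

\bibitem[DJN22]{DJN}
S.~Dyatlov, L.~Jin, and S.~Nonnenmacher,
\emph{Control of eigenfunctions on surfaces of variable curvature},
J. Amer. Math. Soc. \textbf{35} (2022), 361--465.

\bibitem[DZ16]{DZ}
S.~Dyatlov and J.~Zahl,
\emph{Spectral gaps, additive energy, and a fractal uncertainty principle},
Geom. Funct. Anal. \textbf{26} (2016), 1011--1094.

\bibitem[Go99]{Go}
W.~Goldman,
\emph{Complex hyperbolic geometry},
Oxford University Press, 1999.

\bibitem[GOR15]{GOR}
K.~Gr\"ochenig, J.~Ortega-Cerd\`a, and J.~L.~Romero,
\emph{Deformation of Gabor systems},
Adv. Math. \textbf{277} (2015), 388--425.

\bibitem[Ha26]{Ha}
X.~Han,
\emph{Schr\"odinger group along the horocycles and Egorov's theorem on compact
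hyperbolic surfaces}, arXiv:2611.04131.

\bibitem[H\"o85]{Ho}
L.~H\"ormander,
\emph{The analysis of linear partial differential operators III},
Springer, 1985.

\bibitem[JM22]{JM}
B.~Jaye and M.~Mitkovski,
\emph{Quantitative uniqueness properties for $L^2$ functions with fast decaying, or
sparsely supported, Fourier transform},
Int. Math. Res. Not. (2022).

\bibitem[KM25]{KM}
E.~Kim and N.~Miller,
\emph{Semiclassical measures on hyperbolic manifolds}, arXiv:2503.01528.

\bibitem[Ko88]{Ko}
P.~Koosis,
\emph{The logarithmic integral I},
Cambridge University Press, 1988.

\bibitem[No26]{No}
S.~Nonnenmacher,
\emph{Quantum ergodicity and semiclassical measures: mathematical results},
arXiv:2606.12098.

\bibitem[Po26]{Po}
A.~Poltoratski,
\emph{Complex analysis in completeness, spectral and scattering problems},
arXiv:2608.28801.

\bibitem[Ra91]{Ra}
M.~Ratner,
\emph{Raghunathan's topological conjecture and distributions of unipotent flows},
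Duke Math. J. \textbf{63} (1991), 235--280.

\bibitem[RS94]{RS}
Z.~Rudnick and P.~Sarnak,
\emph{The behaviour of eigenstates of arithmetic hyperbolic manifolds},
Comm. Math. Phys. \textbf{161} (1994), 195--213.

\bibitem[SW00]{SW}
N.~Shah and B.~Weiss,
\emph{On actions of epimorphic subgroups on homogeneous spaces},
Ergodic Theory Dynam. Systems \textbf{20} (2000), 567--592.

\bibitem[SZ07]{SZ}
J.~Sj\"ostrand and M.~Zworski,
\emph{Fractal upper bounds on the density of semiclassical resonances},
Duke Math. J. \textbf{137} (2007), 381--459.

\bibitem[WZ11]{WZ}
J.~Wunsch and M.~Zworski,
\emph{Resolvent estimates for normally hyperbolic trapped sets},
Ann. Henri Poincar\'e \textbf{12} (2011), 1349--1385.

\bibitem[Zw12]{Zw}
M.~Zworski,
\emph{Semiclassical analysis},
Graduate Studies in Mathematics \textbf{138}, AMS, 2012.

\end{thebibliography}

\end{document}
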